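\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}

\title[Sharp loss of memory]{A sharp loss of memory in the random transposition dynamics on regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Form a graph of degree $2d\ge4$ from $d$ permutations of $n$ labels, and let each permutation perform its own random transposition walk, at about $n/2$ steps per unit of time. The labeled graph needs time $\log n$ to mix. We show that its isomorphism class loses its memory abruptly at the finite time $t_c=\log(2d-1)$. From a typical start, the total variation distance to equilibrium tends to one at every time before $t_c$. At every time after $t_c$, the law of the whole graph is contiguous to equilibrium, the short cycle counts are an asymptotically sufficient statistic, and the distance converges to an explicit Poisson profile of mean at most $1/(2\sqrt d)$. We also determine all deterministic starts from which $O(n)$ transpositions suffice. They are those in which the number of fixed points of a word grows at most exponentially with its length, and they include all graphs of logarithmic girth.
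\end{abstract}

\maketitle

\section{Introduction}

We first explain the question and the answer informally. Ganguly and Pal \cite{GP14} let random transpositions act on the permutation model of a random regular graph. They found that the short cycles evolve as independent birth-and-death chains, and from this they obtained the evolution of polynomial eigenvalue statistics. Short cycles occupy a vanishing part of the graph. What does the rest of the graph remember?

With vertex labels, it remembers a great deal. A positive fraction of the edges is still in place at any fixed time. But eigenvalues, cycle counts and all other graph parameters ignore the labels. Once the labels are erased, every regular graph with few short cycles looks locally like the same tree, and it is not clear that the surviving edges can be found.

We answer the question for the ergodic version of the dynamics, in which the $d$ permutations receive independent transpositions. An edge survives until time $t$ with probability about $e^{-t}$. If $(2d-1)e^{-t}>1$, the survivors percolate and form a subgraph that an independent random graph would not contain. Our main result is that this is the only macroscopic trace of the initial state. As soon as $(2d-1)e^{-t}<1$, the evolved graph, conditioned on its short cycle counts, is close in total variation to a fresh random graph with those counts. From then on, birth-and-death chains of the kind studied in \cite{GP14} carry all the dependence on the start. This holds for every statistic at once, including the full list of eigenvalues.

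\subsection{Formal description of the model}
Fix $d\ge2$ and put
\[
D=2d-1,\qquad t_c=\log D .
\]
A tuple $\pi=(\pi_1,\dots,\pi_d)\in S_n^d$ is identified with the graph on $[n]$ having an edge $u\to\pi_i(u)$ of color $i$ for all $u$ and $i$. The uniform law $\U$ on $S_n^d$ is the permutation model. Two tuples give isomorphic colored graphs exactly when they are simultaneously conjugate.

Give each color $i$ and each pair $\{a,b\}\subset[n]$ an independent Poisson clock of rate $1/n$. When it rings, replace $\pi_i$ by $(a\,b)\pi_i$. This exchanges the heads of two edges, which we say are \emph{touched}. Let $\pi(t)$ be this chain, started at $\alpha$, and let $P_t$ be its semigroup. It is reversible with respect to $\U$.

To erase the labels, let $\mu_t$ be the law of $\gamma\pi(t)\gamma^{-1}$, where $\gamma\in S_n$ is uniform and independent. Put
\[
L_t=\frac{d\mu_t}{d\U},\qquad \Delta_n(\alpha,t)=d_{TV}(\mu_t,\U).
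\]
Then $\Delta_n(\alpha,t)$ is the total variation distance from equilibrium of the isomorphism class of $\pi(t)$.

\subsection{Notation and definitions}
Walks in the graph are described by words in the letters $\pi_i^{\pm1}$. For a nonempty reduced word $w$ of length $\abs w$, let $\Fix_w(\pi)$ be the number of vertices from which the walk reading $w$ is closed.

As in \cite{JP14,GP14}, $\Ww'$ is the set of nonempty cyclically reduced words up to rotation and inversion, and $h(w)$ is the largest $m$ such that $w$ is an $m$th power. Let $C_w(\pi)$ count the cycles with word $w$. Under $\U$, the family $(C_w)_{w\in\Ww'}$ converges in law to
\[
Q=\bigotimes_{w\in\Ww'}\Poi(1/h(w));
\]
see \cite{JP14}. Let $\mathcal F_k$ be the $\sigma$-algebra generated by $(C_w)_{\abs w\le k}$.

\begin{defn}[The limiting profile]
For nonnegative integers $c=(c_w)_{w\in\Ww'}$, let
\[
Q_{c,t}=\bigotimes_{w\in\Ww'}\mathrm{Bin}\big(c_w,e^{-t\abs w}\big)*\Poi\Big(\frac{1-e^{-t\abs w}}{h(w)}\Big),
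\qquad \Psi(c,t)=d_{TV}(Q_{c,t},Q).
\]
\end{defn}

\begin{defn}[Initial conditions]
A \emph{$k$-tangle} is a connected subgraph with at most $k$ edges, minimum degree at least two, and more edges than vertices. A sequence $\alpha_n\in S_n^d$ is \emph{tangle free} if, for every $k$, only finitely many $\alpha_n$ contain a $k$-tangle. It has \emph{growth $\kappa$} if
\[
\sup_n\sup_w e^{-\kappa\abs w}\,\Fix_w(\alpha_n)<\infty .
\]
\end{defn}

We write $\nu_n\triangleleft\nu_n'$ (contiguity) if $\nu_n'(A_n)\to0$ implies $\nu_n(A_n)\to0$. Norms of functions on $S_n^d$ are taken with respect to $\U$. The letter $K$ denotes finite constants that do not depend on $n$ and may change from line to line.

\section{Main Results}

The first theorem concerns a typical start.

\begin{thm}\label{thm:typical}
Let $\alpha_n$ have law $\U$, and let $c$ have law $Q$.
\begin{enumerate}[(i)]
\item If $t<t_c$, then $\Delta_n(\alpha_n,t)\to1$ in probability.
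\item If $t>t_c$, then $\Delta_n(\alpha_n,t)\to\Psi(c,t)$ in law. Moreover, $\Psi(c,t)<1$ almost surely and $\E\Psi(c,t)\le 1/(2\sqrt d)$.
\end{enumerate}
\end{thm}

So the limiting profile jumps at $t_c$. Note that $\E\Delta_n(\alpha_n,t)$ is the distance between two unlabeled snapshots of the stationary chain, taken time $t$ apart, and two independent graphs. These can therefore be told apart with vanishing error before $t_c$, and not after $t_c$. The last statement remains true if the colors and directions of the edges are erased too, because our test for (i) does not use them.

Theorem \ref{thm:typical} comes from a statement about deterministic starts.

\begin{thm}\label{thm:deterministic}
Let $\alpha_n\in S_n^d$.
\begin{enumerate}[(i)]
\item If $t<t_c$ and $\Fix_w(\alpha_n)=o(n)$ for every $w$, then $\Delta_n(\alpha_n,t)\to1$.
\item For every $t>t_c$ there is $\kappa(t)>0$, depending only on $d$ and $t$ and tending to infinity with $t$, with the following property. If $(\alpha_n)$ is tangle free and has growth $\kappa(t)$, then $\mu_t$ and $\U$ are mutually contiguous, and
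\begin{equation}\label{eq:sufficient}
\lim_{k\to\infty}\limsup_{n\to\infty}\norm{L_t-\E_\U[L_t\mid\mathcal F_k]}_1=0 .
\end{equation}
If also $C_w(\alpha_n)\to c_w$ for every $w$, then $\Delta_n(\alpha_n,t)\to\Psi(c,t)<1$.
\end{enumerate}
\end{thm}

Equation \eqref{eq:sufficient} is the precise sense in which only the short cycles are remembered. The next theorem makes no assumption on the start.

\begin{thm}\label{thm:linear}
For any sequence $\alpha_n\in S_n^d$, the following are equivalent.
\begin{enumerate}[(i)]
\item There is $\kappa<\infty$ such that $\Fix_w(\alpha_n)\le e^{\kappa\abs w}$ for all $n$ and $w$.
\item $\lim_{t\to\infty}\limsup_{n\to\infty}\Delta_n(\alpha_n,t)=0$.
\item $\limsup_{n\to\infty}\Delta_n(\alpha_n,t)<1$ for some $t<\infty$.
\end{enumerate}
\end{thm}

A sequence of girth at least $b\log n$ is tangle free and has growth $1/b$. Theorem \ref{thm:deterministic} therefore gives the following.

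\begin{cor}
For every $b>0$ there is $t_0=t_0(b,d)$ such that the following holds. If $\alpha_n$ has girth at least $b\log n$ and $t\ge t_0$, then $\Delta_n(\alpha_n,t)\to\Psi(0,t)$. Every isomorphism invariant property that holds with high probability in the permutation model then holds with high probability for $\pi(t)$.
\end{cor}

Friedman's bound $2\sqrt{2d-1}+o(1)$ on the nontrivial eigenvalues \cite{Fr08} is one such property. The initial graph need not expand, or even be connected.

\subsection{Relevant literature and comparison with the labeled chain}
Cycle counts and linear eigenvalue statistics of the permutation model were studied in \cite{DJPP}, for growing graphs in \cite{JP14}, and under transpositions in \cite{GP14}. In \cite{GP14} all $d$ permutations are multiplied by the same transposition. That chain conserves $\pi_1^{-1}\pi_2$, so it does not mix even up to isomorphism. This is why we use independent clocks. Lemma \ref{lem:cycles} below adapts the birth-and-death analysis of \cite{GP14} to them.

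By the theorem of Diaconis and Shahshahani \cite{DS81}, the labeled chain mixes at time $(1+o(1))\log n$ in our units. Jain and Sawhney \cite{JS24} describe its law near that time. At bounded times, the cycles of a single permutation were analyzed by Berestycki and Durrett \cite{BD06}, Schramm \cite{Sch05} and Berestycki \cite{Be11}. We use their comparison with a random graph, and their count of small fragments, in Lemma \ref{lem:reference}. The work on switch chains, from \cite{CDG07} to \cite{Ro26}, concerns labeled graphs, where untouched edges force at least order $n\log n$ steps.

The closest results on unlabeled graphs concern the detection of correlation between two Erd\H{o}s--R\'enyi graphs. See Wu, Xu and Yu \cite{WXY}, Ding and Du \cite{DD22}, and Feng \cite{Fe25}, who found the threshold for bounded average degree. Our test before $t_c$ is the dense common subgraph test of those papers. The idea of hiding a correspondence by relabeling small pieces appears in \cite{GML21}. Kunisky and Yu \cite{KY24} and Yu \cite{Yu26} study the computational problem of detecting a random lift after some of its edges are resampled.

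Densities that are governed by short cycles are familiar from small subgraph conditioning \cite{RW94,Ja95}. That method rests on a second moment computation, and we make none. We bound the Dirichlet energy of the square root of a density, using a Liouville theorem for relabeling moves on a random tree. These moves resemble the kinetically constrained models of \cite{MT13}, whose ergodicity is also decided by a peeling process.

We do not treat the time $t=t_c$ itself, or the switch chain on simple graphs.

\section{Properties of the limiting tree}\label{sec:tree}

Fix $t>t_c$, and note that $t>1$. Let
\[
p_k=e^{-tk}\frac{(tk)^{k-1}}{k!}\quad(k\ge1),\qquad q=\sum_{k<\infty}p_k,\qquad p_\infty=\theta=1-q .
\]
This is the law of the total size of a $\Poi(t)$ branching process. We use the standard facts that $0<q=e^{-t\theta}<1$, that $\sum_{k<\infty} p_k/k=q-tq^2/2$, and that $G(z)=\sum_{k<\infty}p_kz^k$ satisfies $G(z)=ze^{t(G(z)-1)}$. Also
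\begin{equation}\label{eq:pk}
e^{-tk}\le p_k\le(te^{1-t})^k,\qquad Dp_1=De^{-t}<1 .
\end{equation}

\subsection{Patterns and moves}
Draw the initial graph $X$ and the evolved graph $Y$ on the same vertices. Their edges form alternating cycles, which we call lines. A line has length $2k$ with probability about $p_k$, and is very long with probability about $\theta$. A pattern is a finite piece of this picture.

\begin{defn}[Patterns]
A \emph{pattern} is either empty, written $\varnothing$, or consists of a \emph{root line} with a \emph{state} $k\in\{1,2,\dots,\infty\}$, together with a $D$-tuple of patterns at each \emph{position} of this line. The positions are $1,\dots,2k-1$ if $k<\infty$, and the nonzero integers if $k=\infty$. A pattern has finitely many lines in total. Lines of finite state are \emph{marked}, and the others are \emph{unmarked}.

A \emph{slot} of a pattern $C$ is a place that holds $\varnothing$. We write $C[x\leftarrow B]$ for the result of putting $B$ in the slot $x$. The pattern with a single line, of state $k$, is denoted by $k$.
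\end{defn}

Think of each position as a \emph{site}, and of each line as attached to its parent site at position $0$. A marked line closes up, and on it we also write $-1$ for the position $2k-1$. Consecutive sites are joined by edges whose types alternate between $X$ and $Y$. The edge from $0$ to $1$ has type $X$, and the edge from $0$ to $-1$ has type $Y$. On an unmarked line, the \emph{type} of position $j$ is the type of the last edge on the way from $0$ to $j$.

The \emph{skeleton} of $C$ consists of the root site, all of every marked line, and the shortest segment of every unmarked line that contains $0$ and the positions holding a nonempty pattern. Let $\abs C$ be its number of sites. Thus $C$ has at most $D\abs C$ lines, and
\[
\abs{C[x\leftarrow B]}=\abs{C[x\leftarrow\infty]}+\abs B-1\qquad(B\ne\varnothing).
\]

If $B$ has root state $\infty$, let $B^X$ be $B$ with the negative positions of its root line emptied, and let $B^Y$ be $B$ with the positive ones emptied. A position is \emph{loose} if all its patterns $B_1,\dots,B_D$ have root state $\infty$.

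\begin{defn}[Moves]
Either move may be applied to any line with a loose position $i$, holding $(B_l)_{l\le D}$.
\begin{enumerate}[(i)]
\item \emph{Opening}, for a line of state $k<\infty$. Change the state to $\infty$. Keep the tuples at positions $j<i$, and move the tuple at each $j>i$ to $j-2k$. Of the positions $i$ and $i-2k$, give $(B_l^X)_l$ to the one of type $X$, and $(B_l^Y)_l$ to the one of type $Y$. All other positions are empty.
\item \emph{Detaching}, for an unmarked line. Empty the positions beyond $i$, as seen from $0$. Replace each $B_l$ by $B_l^X$ if $i$ has type $X$, and by $B_l^Y$ otherwise.
\end{enumerate}
A \emph{solution} is a real function $y$ on patterns that is unchanged by both moves and satisfies, for every slot $x$ of every $C$,
\begin{equation}\label{eq:harmonic}
y(C)=\sum_{k\le\infty}p_k\,y(C[x\leftarrow k]).
\end{equation}
Its \emph{increments} are the numbers $y(C[x\leftarrow k])-y(C)$.
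\end{defn}

If $y$ is a solution, so is $B\mapsto y(C[x\leftarrow B])$. We use this repeatedly.

\subsection{A Liouville theorem}
The first lemma will show that every line can eventually be opened.

\begin{lemma}\label{lem:peel}
There is no $x\in(0,1)$ with $x=\sum_{k<\infty}p_kz^{2k-1}$, where $z=1-(1-x)^D$.
\end{lemma}

\begin{proof}
Such an $x$ would satisfy $xz=G(z^2)$, so that $u:=z/x=e^{t(1-xz)}$. Since $t>\log D$, it is enough to prove that
\begin{equation}\label{eq:peel}
\log u\le(1-xz)\log D\qquad\text{for all }x\in(0,1).
\end{equation}

First let $D=3$ and $r=1-x$, so that $u=1+r+r^2$ and $z=1-r^3$. If $r\ge1/2$, then $z\log3<1$ and $u/3=1-x+x^2/3\le e^{-x}$, which gives \eqref{eq:peel}. If $r\le1/2$, integrate the bound $(\log u)'\le1+r(1-r)$ to get
\[
\log u\le r+\frac{r^2}2-\frac{r^3}3\le r\Big(1.075+\frac{r^2}2\Big)\le(r+r^3-r^4)\log3=(1-xz)\log 3 .
\]

For general $D$, put $v=D/u\in(1,D)$. Then \eqref{eq:peel} reads $(\log v)/v\ge z^2(\log D)/D$. This is clear if $v\ge e$. For fixed $z$, the number $v=D(1-(1-z)^{1/D})/z$ increases with $D$, while $(\log D)/D$ decreases for $D\ge3$. Since $(\log v)/v$ increases on $[1,e]$, the case $v<e$ follows from $D=3$.
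\end{proof}

\begin{lemma}\label{lem:bounded}
Every bounded solution is constant.
\end{lemma}

\begin{proof}
Call a pattern \emph{openable} if its root state is $\infty$, or if its root line is marked and has a position whose $D$ patterns are all openable. A sequence of openings turns an openable pattern into one with root state $\infty$.

Grow a random pattern from $\varnothing$. First give the root line a state with law $(p_k)_{k\le\infty}$. In each later generation, fill all slots on marked lines with independent states of the same law. The probability $x_m$ that the pattern is not openable after $m$ generations satisfies
\[
x_1=q,\qquad x_{m+1}=\sum_{k<\infty}p_k\big(1-(1-x_m)^D\big)^{2k-1}.
\]
By Lemma \ref{lem:peel} it decreases to zero. Stop when the pattern is first openable, and open it. By \eqref{eq:harmonic} and optional stopping, we obtain a random pattern $U$ with root state $\infty$ such that
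\begin{equation}\label{eq:neutral}
y(\varnothing)=\E\,y(U)\quad\text{for every bounded solution }y .
\end{equation}
Hence filling any slot with an independent copy of $U$ preserves the mean of $y$.

Let $U_l,U_l'$, $l\le D$, be independent copies of any $U$ with these properties. Let $V$ have root state $\infty$, with $(U_l^X)_l$ at position $1$ and $(U_l^Y)_l$ at position $-1$. Define $V'$ in the same way, but with $(U_l'^{\,Y})_l$ at position $-1$. We claim that
\begin{equation}\label{eq:twins}
y(1)=\E\,y(V),\qquad y(k)=\E\,y(V')\quad(2\le k\le\infty).
\end{equation}
For $k=1$, fill position $1$ with $(U_l)$ and open there. For $k\ge2$, fill positions $1$ and $-1$ with $(U_l)$ and $(U_l')$. Then open at $1$ if $k<\infty$, or detach at $1$ if $k=\infty$, and finally detach at $-1$. This proves \eqref{eq:twins}.

It follows that the mixture $U^+$, equal to $V$ with probability $p_1$ and to $V'$ otherwise, again satisfies \eqref{eq:neutral}. Let $\delta(U)$ be the total variation distance between the law of $(U^X,U^Y)$ and the product of its marginals. Then $d_{TV}(V,V')\le D\delta(U)$. The two halves of $V'$ are independent and have the same laws as those of $V$. Therefore
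\[
\delta(U^+)\le Dp_1\,\delta(U).
\]
As $Dp_1<1$, iteration makes $\delta(U)$ arbitrarily small. So \eqref{eq:twins} shows that $y(k)$ does not depend on $k$, and by \eqref{eq:harmonic} it equals $y(\varnothing)$. Applying this in every slot shows that all increments vanish.
\end{proof}

We need the same conclusion for unbounded solutions.

\begin{prop}\label{prop:liouville}
If a solution $y$ has bounded increments, then $y(\infty)=y(\varnothing)$.
\end{prop}

\begin{proof}
Let the increments be bounded by $M$. For distinct slots $x,z$ of $C$ and a fixed pattern $B$, the function
\[
B'\mapsto y(C[x\leftarrow B][z\leftarrow B'])-y(C[z\leftarrow B'])
\]
is a bounded solution, and so is constant. Thus the effects of filling distinct slots add. A pattern with root state $k$, holding $B_{j,l}$ in the $l$th place of position $j$, has value
\[
y(k)+\sum_{j,l}g_k^{j,l}(B_{j,l}).
\]
Here each $g_k^{j,l}$ is a solution that vanishes at $\varnothing$ and has increments bounded by $M$.

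Detaching at $\pm1$ shows that $g_\infty^{j,l}=0$ for $\abs j\ge2$. It also shows that
\[
g_\infty^{1,l}(B)=g_\infty^{1,l}(B^X),\qquad g_\infty^{-1,l}(B)=g_\infty^{-1,l}(B^Y)
\]
whenever $B$ has root state $\infty$.

Let $2\le k<\infty$. Opening at position $1$ gives $g_k^{2,l}=g_\infty^{2-2k,l}=0$. Opening at position $2$ then gives $y(k)=y(\infty)$. Writing $\partial y=y(\infty)-y(\varnothing)$, we get from \eqref{eq:harmonic} that $\partial y=p_1(y(\infty)-y(1))$.

Now put $y_l=g_1^{1,l}-g_\infty^{1,l}-g_\infty^{-1,l}$. Opening a root line of state $1$ gives
\[
\sum_{l\le D}y_l(B_l)=y(\infty)-y(1)
\]
for all $B_1,\dots,B_D$ with root state $\infty$. Call a solution \emph{flat} if it is constant on patterns with root state $\infty$. We have shown that every $y_l$ is flat, and that
\begin{equation}\label{eq:linear}
\partial y=p_1\sum_{l\le D}\partial y_l .
\end{equation}

If $y$ is itself flat, then $y_l=g_1^{1,l}$, whose increments are bounded by the same $M$. By \eqref{eq:linear}, the supremum of $\abs{\partial y}$ over flat solutions with increments bounded by $M$ is at most $Dp_1$ times itself. It is therefore zero, for every $M$. A second use of \eqref{eq:linear} gives $\partial y=0$ in general.
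\end{proof}

\subsection{Approximate solutions}
In a finite graph the relations hold only approximately, and we will need two roots. In the rest of the paper, $C$ and $C'$ denote ordered pairs of patterns. Slots and moves are defined as before, and sizes are added.

\begin{prop}\label{prop:stability}
There are $\e=\e(t)>0$ and $R,K<\infty$, with $\sum_{k<\infty}p_ke^{2\e k}<\infty$, such that the following holds. Let $\eta>0$, and let $y$ be a bounded function on pairs of patterns that satisfies
\begin{enumerate}[(a)]
\item $\abs{y(C)-\sum_{k\le\infty}p_k\,y(C[x\leftarrow k])}\le\eta e^{\e\abs{C[x\leftarrow\infty]}}$ for every slot $x$;
\item $\abs{y(C)-y(C')}\le\eta e^{\e\abs C}$ for every opening $C\to C'$, and for every detaching $C\to C'$ with $\abs C-\abs{C'}\le R$.
\end{enumerate}
Then, for all $C$, $x$ and $k\le\infty$,
\[
\abs{y(C[x\leftarrow k])-y(C)}\le K\eta e^{\e\abs{C[x\leftarrow k]}}.
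\]
For large $t$ one can take $\e=t/4$.
\end{prop}

\begin{proof}
Let
\[
a=\sup_{C,x}e^{-\e\abs{C[x\leftarrow\infty]}}\abs{y(C[x\leftarrow\infty])-y(C)}<\infty .
\]
For $k<\infty$, we can pass from $C[x\leftarrow k]$ to $C[x\leftarrow\infty]$ by filling the $D$ slots at position $1$ with $\infty$, opening there, and emptying $2D$ places that hold $\infty$. Hence
\begin{equation}\label{eq:ktoinf}
\abs{y(C[x\leftarrow k])-y(C[x\leftarrow\infty])}\le(3Da+\eta)\,e^{\e(\abs{C[x\leftarrow\infty]}+2k)} .
\end{equation}
So it suffices to prove $a\le K\eta$. By (a) and \eqref{eq:ktoinf},
\[
a\le\eta+(3Da+\eta)\sum_{k<\infty}p_ke^{2\e k}.
\]
By \eqref{eq:pk}, this settles the case of large $t$ and $\e=t/4$.

For general $t>t_c$, suppose that no choice of $\e,R,K$ works. Then there are functions $y_j$ with parameters $\e_j\to0$, $R_j\to\infty$ and $\eta_j/a_j\to0$. Choose $(C_j,x_j)$ attaining at least half of the supremum $a_j$, and define, on single patterns,
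\[
\tilde y_j(B)=\frac{y_j(C_j[x_j\leftarrow B])-y_j(C_j)}{a_j\,e^{\e_j\abs{C_j[x_j\leftarrow\infty]}}}.
\]
By \eqref{eq:ktoinf}, for large $j$ we have
\[
\abs{\tilde y_j(B[x\leftarrow k])-\tilde y_j(B)}\le(3D+2)e^{\e_j\abs{B[x\leftarrow k]}} .
\]
A subsequence therefore converges pointwise to a function $\tilde y$ with bounded increments. It is unchanged by all moves. It satisfies \eqref{eq:harmonic} by dominated convergence, since $p_k$ decays exponentially. But $\abs{\tilde y(\infty)-\tilde y(\varnothing)}\ge1/2$, contrary to Proposition \ref{prop:liouville}.
\end{proof}

\section{Smoothness of the density}

\subsection{Heuristic arguments}
At time $t>1$, the product of the transpositions consists of small cycles, together with a roughly uniform permutation of about $\theta n$ points. One more transposition inside the uniform part changes nothing. So the density of the unlabeled graph hardly changes under a transposition, provided that the graph reveals almost nothing about whether the two edges involved lie in the uniform part.

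To see that it reveals almost nothing, we vary the hidden correspondence between old and new vertices while keeping both graphs fixed. Exchanging the partners of two vertices produces exactly the moves of Section \ref{sec:tree}. The conditional mean of a function of the new graph, given the pattern around two edges, is then an approximate solution, and Proposition \ref{prop:stability} applies.

It would not be enough to permute the finite components formed by the small cycles. Their edges have density $q>e^{-t}$, and they still percolate for some time after $t_c$.

\subsection{A reference law}
A \emph{marked permutation} is a permutation $\sigma$ together with a set $S$ of its cycles. Let $\rho_t$ be the law on marked permutations of $[n]$ proportional to the weight
\begin{equation}\label{eq:weight}
\prod_{c\in S}np_{\abs c}.
\end{equation}
Put $\lambda_k=np_k/k$. The marked permutations of $m$ points with $n_k$ marked $k$-cycles, for each $k$, have total weight
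\begin{equation}\label{eq:total}
m!\prod_k\frac{\lambda_k^{n_k}}{n_k!}\qquad\text{if }\sum_k kn_k\le m .
\end{equation}
So $\rho_t$ can be sampled as follows. Take independent $N_k\sim\Poi(\lambda_k)$, conditioned on $W:=\sum kN_k\le n$. Place the marked cycles uniformly, and permute the remaining points uniformly. The conditioning event fails with exponentially small probability.

\begin{lemma}\label{lem:reference}
Let $t>1$ and $\delta>0$. Let $\sigma_s$ be the transposition walk on $S_n$ started at the identity. The law of $\sigma_{t+\delta}$ is contiguous with respect to that of $\xi\sigma$, where $\sigma\sim\rho_t$ and $\xi$ is an independent copy of $\sigma_\delta$.
\end{lemma}

\begin{proof}
Draw an edge for every transposition used up to time $t$. Each tree component of this multigraph is the support of a cycle of $\sigma_t$. Let $S$ be the set of these cycles, let $A$ be the set of the remaining points, and let $m=\abs A$. It is classical \cite{Bol,Pi90} that the following event has probability close to one when $J$ is large: $\abs{m-\theta n}\le J\sqrt n$, and all but at most $J$ points of $A$ lie in one component. We work on this event.

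\smallskip\noindent\textbf{Step 1.} We compare the law of $S$ with its law under $\rho_t$. The multigraph on $m'$ given points is connected with probability at most $(1-e^{-tm'/n})^{m'-1}$. Indeed, in a breadth-first search, every point other than the root must succeed in one of its first $m'$ independent attempts to join the vertex being explored. Also, $j\le J$ given points span at least $j$ edges with probability $O(n^{-j})$. By Cayley's formula, the probability of our event with $n_k$ tree components of size $k$, for each $k$, is at most
\[
K\,\frac{n!}{m!}\prod_k\frac1{n_k!}\Big(\frac{k^{k-2}(t/n)^{k-1}}{k!}\Big)^{n_k}
e^{-\frac tn\left[\binom n2-\binom m2\right]}\,(1-e^{-tm/n})^m .
\]
Divide by $\prod_k e^{-\lambda_k}\lambda_k^{n_k}/n_k!$. By Stirling's formula the ratio is at most $Ke^{n\varphi(m/n)}$, where
\[
\varphi(u)=q-\frac{tq^2}2-(1-u)+\frac{t(1-u)^2}2+u\log\frac{1-e^{-tu}}u .
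\]
Since $\varphi(\theta)=\varphi'(\theta)=0$, the ratio is bounded. Given the counts, $S$ is uniform under both laws.

\smallskip\noindent\textbf{Step 2.} We bound the characters of $\sigma_t|_A$. Trace one of its cycles backward through merges. As it is not a tree component, we reach a piece that was created by a split. Different cycles give different pieces. Pieces of size at most $j$ are created at rate at most $2j$. By Markov's inequality, with probability close to one, $\sigma_t|_A$ has at most $Kj^3$ cycles of length at most $j$, for all $j$.

Let $\lambda=(m-k,\nu)$ be a partition of $m$ with $k\ge1$. Expanding the Jacobi--Trudi determinant \cite{Mac} along its first row gives
\[
\chi_\lambda(\sigma_t|_A)=\sum_{I}(-1)^{k-\abs I}\chi_{\nu/1^{k-\abs I}}(\sigma_t|_I),
\]
where $I$ runs over the invariant subsets of $A$ of size at most $k$. Separating the cycles at length $k^{1/4}$, we see that each $I$ has at most $r=\lceil (K+1)k^{3/4}\rceil$ cycles. So there are at most $(Kk^3+1)^r$ terms. Each has absolute value at most $k^r$, by the Murnaghan--Nakayama rule. Hence $\abs{\chi_\lambda(\sigma_t|_A)}\le\exp(Kk^{4/5})$.

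\smallskip\noindent\textbf{Step 3.} The element $\sum_{a<b}(1-(a\,b))$ of the group algebra of $S_m$ acts in the representation $\lambda$ as the scalar
\begin{equation}\label{eq:gap}
\binom m2-\sum_{(i,j)\in\lambda}(j-i)\ \ge\ \frac{m(m-\lambda_1)}2 ;
\end{equation}
see \cite{DS81}. Let $\mathcal L$ be the generator of the walk, and let $\mathcal L_A$ be the part of it that uses pairs inside $A$. Run $\mathcal L_A$ for time $\delta$, starting from $\sigma_t$. Condition on $S$ and on the cycle type of $\sigma_t|_A$. The resulting permutation of $A$ has a density with respect to the uniform law whose squared $L^2$ norm is at most
\[
\sum_{\lambda}\chi_\lambda(\sigma_t|_A)^2e^{-\delta m(m-\lambda_1)/n}\le\sum_{k\ge0}e^{3\sqrt k+Kk^{4/5}-\delta\theta k/2}<\infty .
\]
Together with Step 1, this shows that the resulting marked permutation is contiguous with respect to $\rho_t$.

Now run $\mathcal L-\mathcal L_A$ for time $\delta$ under both laws. This preserves contiguity. Since $\mathcal L$ is central, it commutes with $\mathcal L_A$, so the first law becomes that of $\sigma_{t+\delta}$. Since $\mathcal L_A$ preserves the uniform law on permutations of $A$, the second becomes that of $\xi\sigma$.
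\end{proof}

\subsection{The energy estimate}
Fix $t>t_c$, and take $\e$ and $R$ from Proposition \ref{prop:stability}. Let $(\sigma_i,S_i)$, $i\le d$, be independent with law $\rho_t$, and let $\gamma\in S_n$ be uniform and independent of them. For $\alpha\in S_n^d$ put
\[
\beta_i=\gamma\sigma_i\alpha_i\gamma^{-1},
\]
and let $L$ be the density of $\beta$ with respect to $\U$.

\begin{prop}\label{prop:energy}
Suppose that the sequence of initial tuples has growth $\e/4$. Let $\tau:S_n^d\to S_n^d$ multiply the coordinate $i_0$ on the left by $(a\,b)$. Then, uniformly in $i_0,a,b$,
\[
\norm{\sqrt L\circ\tau-\sqrt L}_2^2\le K/n .
\]
\end{prop}

We first connect this model with patterns. Let $X$ be the graph of $\alpha$, and let $Y$ be the graph of $\beta$ on a second copy of $[n]$. A \emph{site} is a pair $(u,\gamma(u))$, consisting of an $X$-half and a $Y$-half. It has $2d$ \emph{ports}, one incoming and one outgoing for each color. Every port meets one $X$-edge and one $Y$-edge, so the ports fall into alternating cycles. These are the \emph{lines}.

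Identify each $X$-edge with its head. A line of color $i$ with $2k$ ports is then a $k$-cycle of $\sigma_i$. It has state $k$ if this cycle is marked, and state $\infty$ otherwise. A site is \emph{free} if all its ports are on unmarked lines. A \emph{configuration} consists of $\beta$, $\gamma$ and the marked lines. By \eqref{eq:weight}, its probability is proportional to the product of $np_k$ over its marked lines.

The two \emph{root ports} are the incoming ports of color $i_0$ at the sites with $Y$-halves $a$ and $b$. At a site entered through one port, list the other $D$ ports in a fixed order. We can then follow a pair of patterns $C$ from the root ports. Let $E_C$ be the event that
\begin{itemize}
\item the lines we meet have the states prescribed by $C$;
\item the sites of the skeleton of $C$ are distinct;
\item the only $X$-edges among these sites, loops included, are those of the skeleton.
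\end{itemize}
Let $p(C)$ be the product of $p_k$ over the states $k\le\infty$ of the lines of $C$. Call $C$ \emph{small} if $e^{\e\abs C}\le n^{3/2}$.

\begin{proof}[Proof of Proposition \ref{prop:energy}]
We may assume that $n$ is large.

\smallskip\noindent\textbf{Step 1.} We show that, uniformly over small $C$,
\begin{equation}\label{eq:prob}
\P(E_C)=p(C)\big(1+O(e^{\e\abs C/2}/n)\big).
\end{equation}

The $X$-edges of the skeleton form a forest on its sites, with $c$ components, say. A placement of this forest in $X$ is determined by the image of one site in each component. Choose these images independently and uniformly. Two sites in different components coincide or are adjacent with probability $O(1/n)$. Within a component, a coincidence or an extra edge requires a uniform vertex to be fixed by one of $O(\abs C^2)$ nonempty reduced words of length at most $\abs C$. By the growth assumption, the number of placements allowed by $E_C$ is
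\[
n^c\big(1-O(\abs C^2e^{\e\abs C/4}/n)\big).
\]

Fix an allowed placement. The probability that $\gamma$ sends the two roots to $a,b$ is $1/(n(n-1))$. Suppose that the skeleton has $e_i$ $Y$-edges and $r$ unmarked lines of color $i$. Then $\sigma_i$ must contain certain marked cycles and $r$ given unmarked paths, some of which may be single points. They are disjoint, because there are no extra $X$-edges. Delete the cycles and contract the paths, leaving $n'=n-e_i$ points. By \eqref{eq:total}, these requirements have probability
\[
\Big(\prod np_k\Big)\,\frac{n'!}{n!}\;\frac{\E\big[(n'-W)_r/(n')_r;\ W\le n'\big]}{\P(W\le n)} .
\]
Here the product runs over the marked lines of color $i$, $(x)_r$ is the falling factorial, and $W$ is unconditioned.

We have $\E W=qn$ and $\E\exp(\abs{W-qn}/\sqrt n)\le K$. By Taylor expansion, the last quotient is $\theta^r(1+O(\abs C^2/n))$. Finally, Euler's formula for the skeleton gives
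\[
c+\#\{\text{marked lines}\}-\sum_ie_i=2 .
\]
So the powers of $n$ cancel, and \eqref{eq:prob} follows. In particular, $\P(E_C)\ge e^{-K\abs C}$.

\smallskip\noindent\textbf{Step 2.} Let $N$ count the sites having some property that is determined by the edges and marks within a fixed distance. We show that
\begin{equation}\label{eq:conc}
\E\big[(N-\E N)^2\mid E_C\big]\le K\abs C^2n\qquad\text{for small }C .
\end{equation}

Changing the $\sigma_i$ or their marks at $j$ points changes $N$ by $O(j)$. Given the numbers of marked cycles, $(\sigma_i,S_i)$ is generated by two uniform permutations, one placing the points and one acting on the unmarked points. Azuma's inequality therefore gives Gaussian tails on the scale $\sqrt n$ about the conditional mean.

We can delete a marked $k$-cycle and insert its points uniformly, one at a time, in the unmarked permutation. This changes $O(k)$ points. Hence the conditional mean is Lipschitz in the counts, for the distance $\sum_kk\abs{n_k-n_k'}$. The inequality $e^{\abs x}\le\abs x+e^x+e^{-x}-1$ gives
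\[
\log\E\exp\Big(n^{-1/2}\sum_kk\abs{N_k-\lambda_k}\Big)\le K\sum_k\Big(\sqrt{kp_k}+kp_ke^{k/\sqrt n}\Big)\le K .
\]
Thus $\E\exp(\abs{N-\E N}/(K\sqrt n))\le K$. Since $\P(E_C)\ge e^{-K\abs C}$, we obtain \eqref{eq:conc}.

\smallskip\noindent\textbf{Step 3.} Let $C\to C'$ be a move as in Proposition \ref{prop:stability}(b), with $C$ and $C'$ small. We show that every function $f=f(\beta)$ satisfies
\begin{equation}\label{eq:move}
\abs{\E[f\mid E_C]-\E[f\mid E_{C'}]}\le\frac{K\abs C}{\sqrt n}\Big(\E[f^2\mid E_C]+\E[f^2\mid E_{C'}]\Big)^{1/2}.
\end{equation}

Take a configuration in $E_C$. Let $v=(v^X,v^Y)$ be the site at the loose position used in the move, and let $u=(u^X,u^Y)$ be a free site outside the skeleton. Replace them by the sites $(v^X,u^Y)$ and $(u^X,v^Y)$. This changes $\gamma$ and leaves $\beta$ unchanged.

For an opening, the marked line through $v$ is cut at $v$ and joined to a line through $u$. We unmark it. The new sites occupy the positions $i$ and $i-2k$. The one containing $v^X$ carries the patterns $B_l^X$, and the other carries the $B_l^Y$. No other marked line is affected, so the weight is divided by $np_k$.

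For a detaching, the half of $v$ that faces the root stays in place. The other half carries off the part of the pattern that the move deletes. The weight is unchanged.

In both cases the new configuration lies in $E_{C'}$, unless $u^X$ has a loop or is adjacent to the skeleton. So the number $F$ of choices of $u$ that lead to $E_{C'}$ is the number of free sites, up to an error $O(\abs C)$.

Let $F'$ be the number of ways in which a given configuration in $E_{C'}$ arises. For an opening, $F'=1$: we exchange the halves of the sites at $i$ and $i-2k$, and mark the line that closes up. For a detaching, we must choose a free site whose relevant half carries a copy of the deleted part, with distinct sites and no extra $X$-edges. Every such site beyond a fixed distance from the skeleton is a valid choice. So $F'$ is a count of the kind in Step 2, up to an error $O(\abs C)$.

There are finitely many possible deleted parts, since $R$ is fixed. By the computation in Step 1, each of these counts, and the number of free sites, has mean at least $n/K$. Counting pairs in two ways gives
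\[
\frac{\E[fF\mid E_C]}{\E[F\mid E_C]}=\frac{\E[fF'\mid E_{C'}]}{\E[F'\mid E_{C'}]} .
\]
By \eqref{eq:conc}, the conditional standard deviations of $F$ and $F'$ are at most $K\abs C/\sqrt n$ times their conditional means. The Cauchy--Schwarz inequality now gives \eqref{eq:move}.

\smallskip\noindent\textbf{Step 4.} Call $f=f(\beta)$ \emph{admissible} if $\E f^2\le1$ and $\abs f\le\sqrt n$. Put $y_f(C)=\E[f\mid E_C]$ for small $C$, and $y_f(C)=0$ otherwise. Let $M\ge1$ be the least number such that
\[
\abs{y_f(C[x\leftarrow k])-y_f(C)}\le Mn^{-1/2}e^{\e\abs{C[x\leftarrow k]}}
\]
for all admissible $f$ and all $C,x,k$. Trivially $M\le2n$. We show that $M\le K$.

If $f$ is admissible, so is $f^2/\sqrt n$. Building a small $C$ one line at a time, we get
\begin{equation}\label{eq:square}
\E[f^2\mid E_C]\le2+D\abs C\,Me^{\e\abs C}.
\end{equation}
We claim that $y_f$ satisfies (a) and (b) of Proposition \ref{prop:stability} with $\eta=K\sqrt{M/n}$. When the exponential factor in (a) or (b) is at least $n$, this follows from $\abs{y_f}\le\sqrt n$. Suppose it is less than $n$. Then (b) follows from \eqref{eq:move} and \eqref{eq:square}.

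For (a), write $C_k=C[x\leftarrow k]$. The events $E_{C_k}$ are disjoint subsets of $E_C$. By \eqref{eq:prob} and the bound $\sum_{k<\infty} p_ke^{2\e k}<\infty$,
\[
\sum_{C_k\text{ small}}\abs{\P(E_{C_k}\mid E_C)-p_k}+\sum_{C_k\text{ not small}}p_k\le\frac Kn\,e^{\e\abs{C_\infty}} .
\]
This also bounds the conditional probability, given $E_C$, that no $E_{C_k}$ with $C_k$ small occurs. Since $\abs f\le\sqrt n$, we obtain (a).

Proposition \ref{prop:stability} now gives $M\le K\sqrt M$, so $M$ is bounded.

\smallskip\noindent\textbf{Step 5.} Let $\mathcal O$ be the event that both root ports are on unmarked lines, and put $H(\beta)=\P(\mathcal O\mid\beta)$. We have $E_{(\infty,\infty)}=\mathcal O\cap E_{(\varnothing,\varnothing)}$. By Step 4 and \eqref{eq:prob}, every admissible $f$ satisfies
\[
\abs{\E[f\,(H-\theta^2)]}\le K/\sqrt n .
\]
Let $s^2=\E(H-\theta^2)^2$. If $s\ge n^{-1/2}$, then $(H-\theta^2)/s$ is admissible. In either case $s\le K/\sqrt n$.

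On $\mathcal O$, replacing $\beta$ by $\tau\beta$ exchanges the heads of two $Y$-edges on unmarked lines. With $\gamma$ and the marked lines kept fixed, this is an involution of $\mathcal O$ that preserves weights. Hence $LH$ is invariant under $\tau$, and
\[
\norm{\sqrt L\circ\tau-\sqrt L}_2\le2\norm{\sqrt L-\sqrt{LH}/\theta}_2
=2\Big(\E\big(1-\sqrt H/\theta\big)^2\Big)^{1/2}\le\frac{2s}{\theta^2}. \qedhere
\]
\end{proof}

\section{Cycle counts and total variation}

\subsection{Slowly varying functions}
The irreducible representations of $S_n^d$ are indexed by tuples of partitions $(\lambda^1,\dots,\lambda^d)$. Let $\Pi_k$ be the projection of $L^2(\U)$ onto the components with $\sum_i(n-\lambda^i_1)\le k$. By \eqref{eq:gap},
\begin{equation}\label{eq:levels}
\begin{split}
\norm{(1-\Pi_k)P_sg}_2&\le e^{-s(k+1)/2}\norm g_2,\\
\norm{(1-\Pi_k)g}_2^2&\le\frac1{(k+1)n}\sum_\tau\norm{g\circ\tau-g}_2^2,
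\end{split}
\end{equation}
where $\tau$ runs over the $d\binom n2$ moves of the chain. A representation with $\lambda_1\ge n-j$ occurs in the action of $S_n$ on $j$-tuples. So $\Pi_kg$ is a linear combination of indicators that given sets of at most $k$ edges are present.

\begin{lemma}\label{lem:lowdegree}
Fix $k$. Let $g$ be conjugation invariant, with $\norm g_2\le1$. For large $n$, on tuples without a $k$-tangle, $\Pi_kg$ equals a polynomial of degree at most $k$ in $(C_w)_{\abs w\le k}$. Its coefficients are bounded in terms of $k$ and $d$.
\end{lemma}

\begin{proof}
Averaging over conjugations shows that $\Pi_kg$ is a linear combination of the numbers of embeddings of colored directed graphs with at most $k$ edges. By M\"obius inversion we may count homomorphisms instead, and these counts factor over components.

The count for a connected graph does not change if we delete a leaf, or identify two edges of one color having the same tail or the same head. We may therefore assume that the graph is a point, a cycle with a cyclically reduced word, or a graph with at least two independent cycles whose homomorphisms are locally injective. In the first case the count is $n$. In the third it is zero, because a locally injective map is injective on fundamental groups, so that its image contains a tangle. In the second case the image must be a cycle, and the count is a fixed linear combination of the $C_w$.

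Under $\U$, a $k$-tangle is present with probability $O(1/n)$, by a first moment bound. By the Poisson limit, $(C_w)_{\abs w\le k}$ takes each value with coordinates in $\{0,\dots,k\}$ with probability bounded below. So the polynomial is bounded on this grid, which bounds its coefficients.
\end{proof}

\subsection{Weak convergence of cycle counts}

\begin{lemma}\label{lem:cycles}
Suppose that $\sup_nC_w(\alpha_n)<\infty$ for every $w$. Fix $k$ and $t$.
\begin{enumerate}[(i)]
\item The number of cycles of length at most $k$ in $\pi(t)$ is tight. With high probability, every $k$-tangle of $\pi(t)$ consists of untouched edges of $\alpha_n$.
\item If $(\alpha_n)$ is tangle free and $C_w(\alpha_n)\to c_w$ for all $w$, then $(C_w(\pi(t)))_w$ converges in law to $Q_{c,t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be the current number of cycles of length at most $2k$. A transposition replaces two edges $e,e'$ by two edges $f,f'$. Call it \emph{exceptional} if each of $e,e'$ is within distance $2k$ of such a cycle. Exceptional transpositions occur at rate $O(M^2/n)$.

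Suppose that a subgraph with at most $2k$ edges and minimum degree at least two contains both $f$ and $f'$. Replacing them by $e,e'$ preserves all degrees, so the transposition is exceptional. Suppose next that a $2k$-tangle contains $f$ but not $f'$. After $f$ is deleted, each of its endpoints lies in a component that contains a cycle, so the transposition is again exceptional.

Only $O(n)$ transpositions close a cycle of length at most $2k$ with a single new edge. Hence $M$ increases at rate $O(1+M^2/n)$, by bounded amounts. Stopping when $M$ exceeds $\log n$, we see that its maximum on $[0,t]$ is tight. With high probability, then, no exceptional transposition occurs. This proves (i).

In case (ii), with high probability there is never a $2k$-tangle. A transposition that is not exceptional then creates or destroys at most one cycle of length at most $k$ in total. Each $w$-cycle is destroyed at rate $\abs w+o(1)$. A $w$-cycle has $\abs w/h(w)$ inequivalent edges. Deleting one leaves a path with $n-O(M)$ embeddings that are not already closed, and each is closed by exactly one transposition. So $w$-cycles are born at rate $\abs w/h(w)+O((1+M^2)/n)$. The counts converge to independent birth-and-death chains with these rates, whose law at time $t$ is $Q_{c,t}$.
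\end{proof}

The next proposition says that tangles are the only obstruction to contiguity.

\begin{prop}\label{prop:ui}
Let $t_c<t'<t$, and let $(\alpha_n)$ have growth $\e(t')/4$. Then
\[
\lim_{M\to\infty}\limsup_{n\to\infty}\mu_t(L_t>M)\le\zeta(t):=\sup_k\limsup_{n\to\infty}\mu_t(\text{there is a $k$-tangle}).
\]
\end{prop}

\begin{proof}
Let $L$ be the density in Proposition \ref{prop:energy}, for the parameter $t'$. Let $\nu$ be the law with density $P_{t-t'}L$. Contiguity passes to finite products and to images, so Lemma \ref{lem:reference} gives $\mu_t\triangleleft\nu$.

Put $g=(P_{t-t'}L)^{1/2}$. The squared Hellinger distance is jointly convex, and a conjugate of a transposition is a transposition. Hence $\norm{g\circ\tau-g}_2^2\le K/n$ for every $\tau$. By \eqref{eq:levels}, $\norm{(1-\Pi_k)g}_2^2\le K/k$.

Let $\mathcal G_k$ be the event that there is no $k$-tangle and there are at most $M_k$ cycles of length at most $k$. By Lemma \ref{lem:cycles}, we can choose $M_k$ so that $\limsup_n\mu_t(\mathcal G_k^c)\le\zeta(t)+1/k$. By Lemma \ref{lem:lowdegree}, $\Pi_kg$ is bounded on $\mathcal G_k$, uniformly in $n$. So if $\U(A_n)\to0$, then
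\[
\limsup_{n\to\infty}\nu(A_n\cap\mathcal G_k)=\limsup_{n\to\infty}\norm{g1_{A_n\cap\mathcal G_k}}_2^2\le K/k .
\]
Let $k_n\to\infty$ slowly. Then $\nu(A_n\cap\mathcal G_{k_n})\to0$, and by contiguity the same holds for $\mu_t$. Thus $\limsup_n\mu_t(A_n)\le\zeta(t)$. Apply this to $A_n=\{L_t>b_n\}$, for an arbitrary sequence $b_n\to\infty$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:deterministic}]
(i) The graphs $\alpha_n$ converge locally to the $2d$-regular tree. Any fixed number of edges are untouched asymptotically independently, each with probability $e^{-t}$. So the untouched subgraph converges locally, in probability, to supercritical bond percolation on this tree. Let $\mathcal K$ be the cluster of the root, let $\deg$ be the degree of the root in it, and let $Z$ be the number of infinite branches of $\mathcal K$ at the root.

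Delete the tree components from the untouched subgraph. In what remains, the number of edges minus the number of vertices, divided by $n$, is asymptotically at least
\[
\E\Big[\frac{\deg}2-1+\frac1{\abs{\mathcal K}}\Big]=\E\Big[\frac{\deg}2-1;\ \abs{\mathcal K}=\infty\Big]=\frac12\,\E(Z-2)_+=:2b>0 .
\]
The first equality holds because the root is uniform in a finite cluster. The second holds because $\E[\deg;\abs{\mathcal K}=\infty]=\E Z+\P(Z=1)$, by the symmetry between the ends of an edge.

So with high probability $\pi(t)$ contains a copy of a subgraph of $\alpha_n$ with $v$ vertices and $m\ge v+bn$ edges. There are at most $K^n$ such subgraphs, even if their edges may be recolored and reversed. Since $(n)_j\ge(n/e)^j$, a copy of any one of them occurs under $\U$ with probability at most $K^nn^{v-m}$. The event therefore has $\U$-probability at most $K^nn^{-bn}\to0$.

(ii) Let $t'=(t+t_c)/2$ and $\kappa(t)=\e(t')/4$, and fix $s\in(t',t)$. By Lemma \ref{lem:cycles}, $\zeta(s)=0$. So $L_s$ is uniformly integrable by Proposition \ref{prop:ui}, and hence so is $L_t=P_{t-s}L_s$.

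For large $M$, the density $L_t$ is close in $L^1$ to $g=P_{t-s}(L_s\wedge M)$, uniformly in $n$. By \eqref{eq:levels}, $\norm{g-\Pi_kg}_2\le Me^{-(t-s)k/2}$. Truncate $\Pi_kg$ to $[0,M]$, which only decreases this error. By Lemma \ref{lem:lowdegree}, the result agrees with an $\mathcal F_k$-measurable function with values in $[0,M]$, outside an event of $\U$-probability $o(1)$. This proves \eqref{eq:sufficient}.

For the remaining claims we may pass to a subsequence along which $C_w(\alpha_n)\to c_w$ for all $w$. Let $\ell_k$ be the density of $Q_{c,t}$ with respect to $Q$ on the coordinates with $\abs w\le k$. By Lemma \ref{lem:cycles}, $\E_\U[L_t\mid\mathcal F_k]$ converges in law to $\ell_k$. So the martingale $(\ell_k)$ is uniformly integrable, and $Q_{c,t}\ll Q$.

Corresponding factors of these two product measures are equivalent. By Kakutani's dichotomy, $\ell=dQ_{c,t}/dQ$ is almost surely positive. By \eqref{eq:sufficient}, $L_t$ converges in law to $\ell$ under $\U$. Le Cam's first lemma gives mutual contiguity, and
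\[
\Delta_n(\alpha_n,t)=\E_\U(1-L_t)_+\longrightarrow\E_Q(1-\ell)_+=\Psi(c,t)<1. \qedhere
\]
\end{proof}

The two remaining proofs use a standard exposure bound, in the style of \cite{BS87}. For fixed $r$, large $n$ and $\abs w=\ell\le\sqrt n$,
\begin{equation}\label{eq:moments}
\E_\U\Fix_w^r\le(Kr\ell^2)^r .
\end{equation}
To see this, expose in turn the walks that read $w$ from $r$ independent uniform vertices. A walk can close only if it starts at a vertex already seen, or if one of its newly exposed edges ends at such a vertex. Given the earlier walks, this has probability at most $Kr\ell^2/n$.

\begin{proof}[Proof of Theorem \ref{thm:typical}]
Fix $\kappa>0$, and choose $r$ with $r\kappa>\log D$. Words longer than $(\log n)/\kappa$ trivially satisfy $\Fix_w\le e^{\kappa\abs w}$. For the others we use \eqref{eq:moments}, which gives, for $M\ge1$,
\[
\U\Big(\sup_we^{-\kappa\abs w}\Fix_w>M\Big)\le M^{-r}\sum_{\ell\ge1}2dD^{\ell-1}(Kr\ell^2)^re^{-r\kappa\ell}=O(M^{-r}).
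\]
So this supremum is tight. Moreover, the size of the smallest tangle tends to infinity in probability, and the cycle counts converge in law to $c$. By Skorokhod's representation, applied along subsequences, we may assume that the hypotheses of Theorem \ref{thm:deterministic} hold almost surely. This proves everything except the bound on $\E\Psi$.

The limiting chain for the word $w$ is reversible with respect to $\Poi(1/h(w))$. Its transition operator has the simple eigenvalues $e^{-jt\abs w}$, $j\ge0$, with the Charlier polynomials as eigenfunctions. Therefore
\[
1+\E\,\chi^2(Q_{c,t},Q)=\prod_{w\in\Ww'}\big(1-e^{-2t\abs w}\big)^{-1}.
\]
At most $dD^{\ell-1}$ elements of $\Ww'$ have length $\ell$. For $t>t_c$, the logarithm of the product is thus at most
\[
\sum_{\ell\ge1}\frac{dD^{\ell-1}}{D^{2\ell}-1}\le\frac{9d}{8D(D-1)}\le\frac3{4d}\le\log\Big(1+\frac1d\Big).
\]
Since $\Psi\le\frac12\sqrt{\chi^2}$, Jensen's inequality gives $\E\Psi(c,t)\le1/(2\sqrt d)$.
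\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Assume (i). Proposition \ref{prop:ui} applies for all large $t$. Every tangle contains a cycle, so Lemma \ref{lem:cycles}(i) gives
\[
\zeta(t)\le\sum_{\ell\ge1}2dD^{\ell-1}e^{\kappa\ell}e^{-t\ell},
\]
which tends to zero as $t\to\infty$. Truncating $L_t$ at $M$ and using \eqref{eq:levels} with $k=0$, we get
\[
\norm{L_{t+s}-1}_1\le2\mu_t(L_t>M)+Me^{-s/2}.
\]
Let $n$, $s$, $M$ and $t$ tend to infinity in this order. This gives (ii), which clearly implies (iii).

Suppose finally that (i) fails, and fix $t$. Along a subsequence there are words $w=w_n$, of length $\ell=\ell_n$, with $\Fix_w(\alpha_n)\ge e^{\kappa_n\ell}$ and $\kappa_n\to\infty$. In particular, $\ell\le\log n$ for large $n$.

An edge lies on at most $\ell$ of the closed walks that read $w$. So we can choose at least $e^{\kappa_n\ell}/\ell^2$ of these walks that are pairwise edge-disjoint. Each is untouched at time $t$ with probability at least $e^{-t\ell}$. The probability that two of them are untouched is at most $e^{t\ell^2/n}$ times the product of their probabilities. By Chebyshev's inequality, with high probability
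\[
\Fix_w(\pi(t))\ge\frac{e^{(\kappa_n-t)\ell}}{2\ell^2}.
\]
The right side, divided by $\ell^2$, tends to infinity. By \eqref{eq:moments} with $r=1$, this conjugation invariant event has $\U$-probability $o(1)$. So $\Delta_n(\alpha_n,t)\to1$ along the subsequence, and (iii) fails.
\end{proof}

\end{document}
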